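\documentclass{article}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}

\title{Right-angled hyperbolic polytopes\\ exist only up to dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Right-angled polytopes of finite volume are known in hyperbolic spaces of dimension up to $8$ and have been ruled out from dimension $13$ on.
We show that there are none in dimension $9$ or more, and no ideal ones in dimension $5$ or more.
The same method bounds the virtual cohomological dimension of word-hyperbolic reflection groups, independently of the dimension of the hyperbolic space on which they act.
\end{abstract}

\section{Introduction}

A {\em polyhedron} of the hyperbolic space $\mathbb{H}^n$, $n\geq 2$, is an intersection of finitely many closed half-spaces, with non-empty interior.
We call it a {\em polytope} if its volume is finite.
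A vertex of a polytope is either {\em finite} or {\em ideal}, that is, at infinity, and a polytope is {\em ideal} if all its vertices are.
A polyhedron is {\em right-angled} if all its dihedral angles are equal to $\pi/2$.
The reflections in the facets of a right-angled polytope generate a lattice, and this is one of the main ways to build hyperbolic manifolds by hand (see \cite{Mar26} for an introduction).\\

The compact case is well understood.
The regular pentagon, dodecahedron and $120$-cell can be made right-angled, and Vinberg observed that there is no compact example for $n\geq 5$ (see \cite{PV05}).\\

Ideal vertices leave more room.
Potyagailo and Vinberg \cite{PV05} described a right-angled polytope in each dimension $n\leq 8$ and proved that there is none for $n\geq 15$.
Dufour \cite{Duf10} lowered this threshold to $n\geq 13$.
As for ideal right-angled polytopes, the regular triangle, octahedron and $24$-cell are examples, and Kolpakov \cite{Kol12} proved that there is none for $n\geq 7$.
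These are the best bounds known to us.
They rest on the inequalities of Nikulin and Khovanskii for the average complexity of faces \cite{Nik81,Kho86}.
Is there a right-angled polytope in dimension $9$, $10$, $11$ or $12$?
Is there an ideal one in dimension $5$ or $6$?
We answer both questions.

\begin{theorem}\label{th:main}
The space $\mathbb{H}^n$ contains a right-angled polytope if and only if $n\leq 8$.
It contains an ideal right-angled polytope if and only if $n\leq 4$.
\end{theorem}

This follows from a sharp lower bound on the size of such a polytope, whose equality cases are exactly the examples just mentioned.

\begin{theorem}\label{th:size}
Let $P$ be a right-angled polytope of $\mathbb{H}^n$, let $x\in P$, and let $d$ be the largest distance from $x$ to the hyperplane of a facet of $P$.
Then
$$
\frac{1}{\sinh^2 d}\leq \mu-n,
$$
with $\mu=9$.
One can take $\mu=5$ if $P$ is ideal and $\mu=2+\sqrt{5}$ if $P$ is compact.
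In each of these three classes and for each $n<\mu$, equality holds for exactly one pair $(P,x)$ up to isometry.
\end{theorem}

The method also applies to polyhedra of infinite volume.
By a {\em reflection group} we mean a discrete group generated by finitely many reflections of some $\mathbb{H}^n$.
Vinberg \cite{Vin84} proved that a cocompact one has $n\leq 29$.
Without cocompactness $n$ is arbitrary, and the relevant quantity is the {\em virtual cohomological dimension} (vcd) of the group, which is equal to $n$ in the cocompact case.
Januszkiewicz and \'Swi\k{a}tkowski \cite{JS03} built word-hyperbolic right-angled Coxeter groups of arbitrarily large vcd, so word-hyperbolicity alone gives no bound.
We show that acting by reflections does give one.

\begin{theorem}\label{th:vcd}
There is an absolute constant $C$ such that every word-hyperbolic reflection group, in any $\mathbb{H}^n$, has vcd at most $C$.
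If its fundamental polyhedron is right-angled, then its vcd is at most $5$.
\end{theorem}

This covers all convex cocompact reflection groups.
It also shows that the groups of \cite{JS03} with vcd at least $6$ are not isomorphic to any reflection group: their finite subgroups have exponent at most $2$, so the polyhedron would be right-angled.
Felikson and Tumarkin \cite{FT05} had found word-hyperbolic Coxeter systems with no realization by reflections of any $\mathbb{H}^n$.
In their examples the system determines the Gram matrix, which is not the case with right angles.
The $120$-cell gives vcd $4$, and we do not know whether $5$ is reached by a right-angled group.
Our constant $C$ is large and does not improve Vinberg's bound.\\

The starting point comes from Fernique's classification of compact packings by two sizes of spheres \cite{Fer18}.
He considers {\em necklaces} of spheres around an edge, writes their dihedral angles as functions of a single parameter, and finds the possible values of this parameter from the fact that the angles add up to $2\pi$.
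We do the same with the facets around a $2$-dimensional face.
To reach a suitable face we repeatedly pass to the facet farthest from a point.
Looking at a farthest face is an idea of Nikulin \cite{Nik80}, also used by Bogachev \cite{Bog19}, for the classification of arithmetic reflection groups.\\

Section~\ref{sec:heights} fixes the notation.
In Section~\ref{sec:necklaces} we attach a critical value to each necklace and find that the largest one is $7$.
Section~\ref{sec:farthest} shows that each further dimension costs one unit, which proves Theorem~\ref{th:main} and the inequality of Theorem~\ref{th:size}.
The equality cases are treated in Section~\ref{sec:equality}.
The two parts of Theorem~\ref{th:vcd} are proven in Sections~\ref{sec:groups1} and \ref{sec:groups2}.

\section{Heights}
\label{sec:heights}

We endow $\mathbb{R}^{n+1}$ with the form $x\cdot y=-x_0y_0+x_1y_1+\dots+x_ny_n$ and see $\mathbb{H}^n$ as the set of vectors $x$ with $x\cdot x=-1$ and $x_0>0$.
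A polyhedron $P$ is defined by the inequalities $x\cdot v\leq 0$, where $v$ ranges over the set $V$ of outer unit normals of its facets.
We identify each facet with its normal.
The {\em height} of $v\in V$ at $x\in P$ is
$$
h_v(x)=-x\cdot v\geq 0.
$$
It is the hyperbolic sine of the distance from $x$ to the hyperplane $v^\perp$.
For $J\subset V$ we set
$$
u(J,x)=\frac{1}{\max_{v\in J}h_v(x)^2},
$$
and we write $u(P,x)$ for $u(V,x)$.
The hyperplanes of the facets of a polytope have no common point, so $u(P,x)$ is then a positive real number.
It is the left-hand side in Theorem~\ref{th:size}.\\

We use two classical facts \cite{And70,Vin85} about a polyhedron whose dihedral angles are all of the form $\pi/m$.
\begin{itemize}
\item If two facets $v$ and $w$ meet with angle $\pi/m$, then $v\cdot w=-\cos(\pi/m)$.
Otherwise $v\cdot w\leq -1$, with equality for two sides of a polygon which meet at an ideal vertex.
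\item If $P$ is a right-angled polytope and $n\geq 3$, then each facet $v$ is a right-angled polytope of $v^\perp\cap\mathbb{H}^n\simeq\mathbb{H}^{n-1}$.
Its outer unit normals are the $w\in V$ which are orthogonal to $v$.
\end{itemize}

\section{Necklaces and their critical values}
\label{sec:necklaces}

Let $F$ be a $2$-dimensional face of a right-angled polytope.
It is a right-angled polygon, whose sides are cut out by a cyclic sequence of facets $v_1,v_2,\ldots$
We call this sequence a {\em necklace}.
Two consecutive facets satisfy $v_i\cdot v_{i+1}=0$ at a finite vertex of $F$ and $v_i\cdot v_{i+1}=-1$ at an ideal one.
The necklace has {\em type} $(k,c)$ if $F$ has $k$ finite and $c$ ideal vertices.
The area of $F$ is $(k+2c-4)\pi/2$, so
$$
k+2c\geq 5.
$$

We work in the hyperbolic plane which contains $F$.
Fix $x\in F$ and write $h_{v_i}(x)=\tan\beta_i$ with $\beta_i\in[0,\pi/2)$.
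Then
$$
v_i=(\tan\beta_i)\,x+\frac{e_i}{\cos\beta_i},
$$
where $e_i$ is a unit vector of the Euclidean plane $x^\perp$.
In the Klein model centered at $x$, the face $F$ is a convex Euclidean polygon with outer normals $e_i$.
The angles $\varphi_i$ between $e_i$ and $e_{i+1}$ are its exterior angles, so they add up to $2\pi$.
Expanding $v_i\cdot v_{i+1}$ gives
$$
\cos\varphi_i=
\begin{cases}
\sin\beta_i\sin\beta_{i+1} & \text{at a finite vertex,}\\
-\cos(\beta_i+\beta_{i+1}) & \text{at an ideal vertex.}
\end{cases}
$$
Let $u=u(F,x)$.
The largest of the $\beta_i$'s is the angle $\beta>0$ such that $\sin^2\beta=1/(u+1)$.
Both expressions above are largest when $\beta_i=\beta_{i+1}=\beta$, and only then.
Hence $\varphi_i\geq\sigma(u)$ at a finite vertex and $\varphi_i\geq\tau(u)$ at an ideal vertex, where
$$
\sigma(u)=\arccos\frac{1}{u+1},\qquad
\tau(u)=\arccos\left(\frac{2}{u+1}-1\right).
$$
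Summing along the necklace yields $k\sigma(u)+c\tau(u)\leq 2\pi$.\\

When $u$ goes from $0$ to $\infty$, the function $k\sigma+c\tau$ increases from $0$ to $(k+2c)\pi/2$, which is larger than $2\pi$.
The equation
$$
k\sigma(u)+c\tau(u)=2\pi
$$
thus has a unique solution $u_{k,c}$, which we call the {\em critical value} of the necklace.
We have shown that
\begin{equation}\label{eq:necklace}
u(F,x)\leq u_{k,c},
\end{equation}
with equality if and only if all the sides of $F$ have the same height at $x$.\\

Table~\ref{tab:critical} gives five critical values.
They are computed with the variable $a=1/(u+1)$, for which $\cos\sigma=a$ and $\cos\tau=2a-1$.
For example, the type $(1,2)$ yields $\cos\sigma=\cos 2\tau$, that is, $8a^2-9a+1=0$, and the only root in $(0,1)$ is $a=1/8$.

\begin{table}[hbtp]
\centering
\begin{tabular}{llll}
$(k,c)$ & equation & $a$ & $u_{k,c}$\\
\hline
$(1,2)$ & $\cos\sigma=\cos2\tau$ & $1/8$ & $7$\\
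$(3,1)$ & $\cos3\sigma=\cos\tau$ & $(\sqrt{2}-1)/2$ & $1+2\sqrt{2}\simeq 3.83$\\
$(0,3)$ & $\cos\tau=-1/2$ & $1/4$ & $3$\\
$(5,0)$ & $\cos\sigma=\cos(2\pi/5)$ & $(\sqrt{5}-1)/4$ & $\sqrt{5}\simeq 2.24$\\
$(2,2)$ & $\cos\sigma=-\cos\tau$ & $1/3$ & $2$
\end{tabular}
\caption{The necklaces with critical value at least $2$. Each equation has a single root $a$ in $(0,1)$.}
\label{tab:critical}
\end{table}

Any other type is, coordinate by coordinate, at least one of $(6,0)$, $(4,1)$, $(3,2)$, $(1,3)$ and $(0,4)$.
Since $\sigma(2)>70^\circ$ and $\tau(2)>109^\circ$, it satisfies $k\sigma(2)+c\tau(2)>2\pi$, so its critical value is less than $2$.
The largest critical value is therefore $7$.
It is $3$ among necklaces with $k=0$, and $\sqrt{5}$ among those with $c=0$.
In each of the three classes of Theorem~\ref{th:size}, the largest critical value is thus $\mu-2$, and a single type reaches it.\\

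The integers in Table~\ref{tab:critical} have a Euclidean meaning.
For an integer $u$, the angles $\sigma(u)$ and $\tau(u)$ are the dihedral angles of the regular simplex and cross-polytope of dimension $u+1$.
The types $(2,2)$, $(0,3)$ and $(1,2)$ describe how these polytopes fit around a face of codimension $2$ in the Delaunay tilings of the face-centered cubic, $D_4$ and $E_8$ lattices.

\section{The farthest facet}
\label{sec:farthest}

Let $x\in P$ and $J\subset V$, and let $v$ be an element of $J$ whose height $s=h_v(x)>0$ is maximal in $J$.
The orthogonal projection of $x$ on the hyperplane of $v$ is
$$
x'=\frac{x+sv}{\sqrt{1+s^2}}.
$$
If $w\in J$ is orthogonal to $v$, then
\begin{equation}\label{eq:scaling}
0\leq h_w(x')=\frac{h_w(x)}{\sqrt{1+s^2}}\leq\frac{s}{\sqrt{1+s^2}}.
\end{equation}
Since $(1+s^2)/s^2=u(J,x)+1$, any non-empty set $J'\subset J$ of vectors orthogonal to $v$ satisfies
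\begin{equation}\label{eq:step}
u(J',x')\geq u(J,x)+1.
\end{equation}

Assume now that $P$ is a right-angled polytope with $n\geq 3$, and take $J=V$.
The facet $Q$ with normal $v$ is defined in $v^\perp$ by the normals orthogonal to $v$.
It therefore contains $x'$ by \eqref{eq:scaling}, and $u(Q,x')\geq u(P,x)+1$ by \eqref{eq:step}.
We repeat this with $(Q,x')$, and so on.
After $n-2$ steps we reach a $2$-dimensional face $F$, of some type $(k,c)$, and a point $y\in F$.
By \eqref{eq:necklace},
\begin{equation}\label{eq:descent}
u(P,x)+n-2\leq u(F,y)\leq u_{k,c}.
\end{equation}
This also holds for $n=2$, with $F=P$.
We have $k=0$ if $P$ is ideal and $c=0$ if $P$ is compact.
In each class we thus have $u_{k,c}\leq\mu-2$, hence
$$
u(P,x)\leq\mu-n.
$$
This is the inequality of Theorem~\ref{th:size}.
Since $u(P,x)>0$, it forces $n<\mu$, that is, $n\leq 8$ in general and $n\leq 4$ for ideal polytopes.
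Together with the examples recalled in the introduction, this proves Theorem~\ref{th:main}.\\

Inequality \eqref{eq:descent} also tells which faces must occur.
A right-angled polytope has a necklace with critical value larger than $n-2$.
For $n=5$ it thus has a face of type $(1,2)$ or $(3,1)$, and for $6\leq n\leq 8$ it has a face of type $(1,2)$.

\section{Equality cases}
\label{sec:equality}

Fix one of the three classes of Theorem~\ref{th:size}, and call a pair $(P,x)$ of this class {\em extremal} if $u(P,x)=\mu-n$.
We first check that the known examples are extremal.\\

For $2\leq n\leq 8$, let $\kappa=(3,1,\ldots,1)$ and consider the integer vectors $v$ such that $v\cdot v=1$ and $\kappa\cdot v=-1$.
They are the outer normals of a right-angled polytope, the one of \cite{PV05}.
(The cone they bound is the nef cone of a del Pezzo surface of degree $9-n$, see \cite[Ch.~8]{Dol12}.)
Since $\kappa\cdot\kappa=n-9$, all the facets have height $1/\sqrt{9-n}$ at the point $\kappa/\sqrt{9-n}$.
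This is an extremal pair for $\mu=9$.

In the two other classes, take a regular polytope with its center.
All the facets have the same height, and the center projects on the center of each facet, so both inequalities in \eqref{eq:descent} are equalities.
The ideal triangle, octahedron and $24$-cell have necklaces of type $(0,3)$, and the pentagon, dodecahedron and $120$-cell have necklaces of type $(5,0)$.
All six are therefore extremal.\\

For uniqueness, we prove by induction on $n$ the following three properties.
\begin{enumerate}
\item[(a)] In an extremal pair $(P,x)$, all the facets have the same height at $x$.
\item[(b)] Two extremal pairs with the same point $x$ and a common facet are equal.
\item[(c)] Any two extremal pairs are isometric.
\end{enumerate}

{\bf Dimension two}.
Equality holds in \eqref{eq:necklace}, which gives (a), and the type is $(1,2)$, $(0,3)$ or $(5,0)$ according to the class.
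The common height is known, and so are the angles $\varphi_i$, which are equal to $\sigma(\mu-2)$ or $\tau(\mu-2)$.
For each of these types, one side and the nature of its two ends determine the cyclic sequence of finite and ideal vertices.
The point $x$ and one side thus determine all the normals, which gives (b).
This cyclic sequence is unique up to rotation, which gives (c).\\

{\bf Higher dimensions}.
Let $(P,x)$ be extremal, and let $Q$, $s$ and $x'$ be as in Section~\ref{sec:farthest}.
The facet $Q$ belongs to the same class as $P$, so
$$
\mu-n+1=u(P,x)+1\leq u(Q,x')\leq\mu-(n-1).
$$
Hence $(Q,x')$ is extremal.
By (a) in dimension $n-1$, all the facets of $Q$ have height $s/\sqrt{1+s^2}$ at $x'$.
By \eqref{eq:scaling}, all the facets of $P$ adjacent to $Q$ then have height $s$ at $x$, and the same argument applies to each of them.
The adjacency graph of the facets is connected, so this proves (a).
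It also shows that every facet, together with the projection of $x$, is extremal.

Let now $(P,x)$ and $(\tilde{P},x)$ be extremal, with a common facet $Q$, and let $R$ be a facet of $Q$.
The facets of $P$ and of $\tilde{P}$ adjacent to $Q$ along $R$ both lie in the hyperplane through $R$ orthogonal to $Q$.
They are extremal for the same point, the projection of $x$, and they have the facet $R$ in common.
They are thus equal by (b) in dimension $n-1$.
By connectedness, $P$ and $\tilde{P}$ have the same facets, which proves (b).

Last, let $(P,x)$ and $(\tilde{P},\tilde{x})$ be extremal.
By (c) in dimension $n-1$, an isometry maps a facet of $\tilde{P}$ onto a facet $Q$ of $P$, and the projection of $\tilde{x}$ to that of $x$.
We extend it to $\mathbb{H}^n$ so that $\tilde{x}$ is sent to the same side of $Q$ as $x$.
The two heights are equal, so $\tilde{x}$ is sent to $x$, and (b) yields (c).
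This completes the proof of Theorem~\ref{th:size}.

\section{Right-angled reflection groups}
\label{sec:groups1}

Let $W$ be a word-hyperbolic reflection group.
It has a fundamental polyhedron $P$ whose dihedral angles are of the form $\pi/m$, and the reflections in the facets of $P$ form a Coxeter system for $W$ \cite{Vin85}.
The {\em nerve} $L$ is the simplicial complex formed by the subsets $S\subset V$ which generate a finite group.
These are the subsets whose Gram matrix $G_S$ is positive definite.
We only use word-hyperbolicity through the fact that $W$ does not contain $\mathbb{Z}^2$.\\

The polyhedron may have no bounded face, so we use the homology of $L$ to guide the descent.
We assume that the vcd of $W$ is $j+1$, with $j\geq 2$.
By a formula of Davis \cite[Cor.~8.5.5]{Dav08}, some full subcomplex of $L$ has non-zero reduced integral cohomology in degree $j$.
By the universal coefficient theorem, it has non-zero homology in degree $j$ over some field, which we fix.\\

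Call a complex {\em $\ell$-minimal} if $\tilde{H}_\ell$ is non-zero for this complex but zero for all its proper full subcomplexes.
If $K$ is $\ell$-minimal and $w$ is any vertex of $K$, then the exact sequence
$$
\tilde{H}_\ell(K-w)\to\tilde{H}_\ell(K)\to\tilde{H}_{\ell-1}(\mathrm{lk}_K\,w)
$$
shows that the link of $w$ has non-zero homology in degree $\ell-1$.
This is a standard argument in the study of the regularity of edge ideals (see, {\em e.g.}, \cite{DHS13}).\\

Fix a point $x$ in the interior of $P$.
Start with $S_0=\emptyset$ and a $j$-minimal full subcomplex $K_0$ of $L$.
For $i=0,\ldots,j-1$, we do the following.
\begin{enumerate}
\item Let $y_i\in\mathbb{H}^n$ be the orthogonal projection of $x$ on the intersection of the hyperplanes of $S_i$, with $y_0=x$.
\item Choose a vertex $w_i$ of $K_i$ whose height $-y_i\cdot w_i$ is maximal, and set $S_{i+1}=S_i\cup\{w_i\}$.
\item Choose a $(j-i-1)$-minimal full subcomplex $K_{i+1}$ of the link of $w_i$ in $K_i$.
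\end{enumerate}
By induction, $S_i$ is a simplex of $L$ and $K_i$ is a full subcomplex of its link.
We denote by $J_i$ the vertex set of $K_i$, so that $J_{i+1}\subset J_i$.
We shall also use that, for any $y\in\mathbb{H}^n$ and any vector $z$,
\begin{equation}\label{eq:cs}
(y\cdot z)^2\geq -z\cdot z.
\end{equation}
Indeed, $z\cdot z+(y\cdot z)^2$ is the square norm of the component of $z$ in the Euclidean space $y^\perp$.\\

Assume for the rest of this section that $P$ is right-angled.
Two facets are then adjacent in $L$ if and only if they are orthogonal, and the simplices of $L$ are the cliques of this graph.
There is no induced $4$-cycle, because it would generate a product of two infinite dihedral groups.
The point $y_{i+1}$ is the projection of $y_i$ on $w_i^\perp$, and $J_{i+1}$ is orthogonal to $w_i$.
Applying \eqref{eq:step} $j-2$ times, we get
$$
u(J_{j-2},y_{j-2})\geq u(J_0,x)+j-2>j-2.
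$$

We claim that the $2$-minimal complex $K=K_{j-2}$ has three pairwise non-adjacent vertices.
Let $v$ be a vertex of $K$.
Its link has non-zero homology in degree $1$, so its graph is not chordal: it contains an induced cycle, which has length at least $5$.
This cycle plays the role of the necklace.
Since $K$ is not a cone, it has a vertex $w\neq v$ which is not adjacent to $v$.
The neighbors of $w$ on the cycle are pairwise adjacent, for otherwise two of them would form an induced $4$-cycle with $v$ and $w$.
There are thus at most two of them, and if there are two they are consecutive.
The rest of the cycle contains two non-adjacent vertices $a$ and $b$, and $\{a,b,w\}$ is the required triple.\\

The vector $z=a+b+w$ satisfies $z\cdot z\leq 3-6=-3$.
By \eqref{eq:cs}, the heights of $a$, $b$ and $w$ at $y_{j-2}$ add up to at least $\sqrt{3}$.
One of them is therefore at least $1/\sqrt{3}$, so $u(J_{j-2},y_{j-2})\leq 3$.
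We get $j-2<3$, and the vcd $j+1$ is at most $5$.
This proves the second part of Theorem~\ref{th:vcd}.

\section{General reflection groups}
\label{sec:groups2}

We keep the construction of Section~\ref{sec:groups1}, but $P$ need not be right-angled any more.
The {\em diagram} of a subset of $V$ is the graph which joins non-orthogonal normals.
We show that each step moves the projection of $x$ away by a definite factor, and then that this cannot go on for long.\\

{\bf The projections}.
For a simplex $S$ of $L$, let $h_S$ be the vector of the heights of its elements at $x$.
The matrix $G_S$ is positive definite with non-positive off-diagonal entries, so the coordinates $a_v$ of $G_S^{-1}h_S$ are non-negative.
The linear projection of $x$ on $S^\perp$ is $x_S=x+\sum_{v\in S}a_vv$, and we set
\begin{equation}\label{eq:D}
D(S)=-x_S\cdot x_S=1+h_S^{T}G_S^{-1}h_S.
\end{equation}
We have $x_S\cdot w\leq 0$ for every $w\in V$.
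The point $y_i=x_{S_i}/\sqrt{D(S_i)}$ thus belongs to $P$.
Let $w'$ be the projection of $w_i$ on $S_i^\perp$.
Since $G_{S_{i+1}}$ is positive definite, we have $0<w'\cdot w'\leq 1$, hence
\begin{equation}\label{eq:increment}
D(S_{i+1})-D(S_i)=\frac{(x_{S_i}\cdot w_i)^2}{w'\cdot w'}\geq h_{w_i}(y_i)^2\,D(S_i).
\end{equation}

{\bf Each step is long}.
We claim that there is an absolute constant $\varepsilon>0$ such that
\begin{equation}\label{eq:long}
h_{w_i}(y_i)^2\geq\varepsilon\qquad\text{for }0\leq i\leq j-1.
\end{equation}
This is a form of the Margulis lemma which does not depend on $n$.\\

Consider a minimal subset of $V$ which generates an infinite group.
It is either a pair with $a\cdot b\leq -1$, or an irreducible affine diagram with at least three nodes, or a Lann\'er diagram \cite[\S6.9]{Hum90}.
The second case would give a copy of $\mathbb{Z}^2$ in $W$, so it does not occur.
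A Lann\'er diagram has three, four or five nodes, and its Gram matrix has a negative eigenvalue.
By the Perron--Frobenius theorem, some convex combination $z$ of its normals satisfies $z\cdot z<0$.
There are finitely many Lann\'er diagrams with four or five nodes.
Those with three nodes are obtained from the triangles $(2,3,7)$, $(2,4,5)$ and $(3,3,4)$ by raising labels, which can only decrease $z\cdot z$.
There is thus an absolute constant $\varepsilon\in(0,1/25]$ such that every Lann\'er diagram has a convex combination with $z\cdot z\leq-\varepsilon$.

The same bound holds for a pair with $a\cdot b\leq-1$ together with a third normal $v$ joined to $a$ or $b$.
Indeed, $v\cdot(a+b)\leq-1/2$, so $z=(2a+2b+v)/5$ satisfies $z\cdot z\leq-1/25$.
By \eqref{eq:cs}, each of these configurations contains, at any point of $P$, a normal whose square height is at least $\varepsilon$.\\

Suppose that \eqref{eq:long} fails for some $i$.
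At $y_i$, the heights of $S_i$ are zero and the square heights of $J_i$ are less than $\varepsilon$.
The set $A=S_i\cup J_i$ therefore contains none of the above configurations.
If $A$ generates a finite group, then $K_i$ is a simplex.
Otherwise $A$ contains a pair with $a\cdot b\leq -1$, which is orthogonal to the rest of $A$.
This rest generates a finite group, since $W$ does not contain $\mathbb{Z}^2$.
Both $a$ and $b$ belong to $J_i$, because $S_i\cup\{w\}$ is a simplex of $L$ for every $w\in J_i$.
Hence $K_i$ is the join of two points with a possibly empty simplex.
In both cases $K_i$ has no homology in positive degree.
This contradicts $j-i\geq 1$ and proves \eqref{eq:long}.\\

{\bf There are few steps}.
Let $s=h_{w_0}(x)$.
Every element of $J_0$, and in particular every $w_i$, has height at most $s$ at $x$.
We have $D(S_1)=1+s^2$, so \eqref{eq:increment} and \eqref{eq:long} give, for $1\leq i\leq j-1$,
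\begin{equation}\label{eq:lower}
D(S_{i+1})-D(S_i)\geq\varepsilon D(S_i)\geq\varepsilon(1+\varepsilon)^{i-1}s^2.
\end{equation}

Let $\Delta$ be the connected component of $w_i$ in the diagram of $S_{i+1}$, and let $q\leq i+1$ be its number of nodes.
The quadratic term in \eqref{eq:D} is a sum of non-negative terms, one for each component.
The left-hand side of \eqref{eq:lower} is therefore at most $h_\Delta^TG_\Delta^{-1}h_\Delta$.
The least eigenvalue of $G_\Delta$ is $1-\cos(\pi/\eta)\geq 2/\eta^2$, where $\eta$ is the Coxeter number of $\Delta$ \cite[\S3.17]{Hum90}.
If $q\neq 2$, the classification of finite Coxeter groups shows that $\eta\leq 10q$, and then
\begin{equation}\label{eq:upper}
D(S_{i+1})-D(S_i)\leq qs^2\,\frac{\eta^2}{2}\leq 50(i+1)^3s^2.
\end{equation}

Let $i_0\geq 1$ be an absolute constant such that $\varepsilon(1+\varepsilon)^{i-1}>50(i+1)^3$ for all $i\geq i_0$.
For such an $i$, the bounds \eqref{eq:lower} and \eqref{eq:upper} are incompatible, so $q=2$.
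This means that $w_i$ is joined to a single node of $S_i$, and that this node was isolated.
From $i_0$ on, each step thus decreases by one the number of isolated nodes.
Since $S_{i_0}$ has at most $i_0$ of them, there are at most $i_0$ such steps, and $j\leq 2i_0$.
This proves the first part of Theorem~\ref{th:vcd}, with $C=2i_0+1$.

\end{document}
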